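\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathsf{F}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\K}{\mathsf{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Trans}{Trans}
\DeclareMathOperator{\Wit}{Wit}
\DeclareMathOperator{\Hv}{Hv}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Isomorphism of Multilinear Maps of Arbitrary Order}
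\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $d$, isomorphism of $d$-multilinear maps between spaces of dimension at most $n$ over $\F_q$ can be decided in deterministic time $q^{O(n)}$. This is polynomial in the cardinality of the spaces. More generally, we compute within this time all elements of a given subgroup of $\GL_n(\F_q)$ that carry one tensor of bounded order to another. The bound $q^{O(n)}$ was recently obtained for tensors of order three. From order four on, we know of no earlier worst-case improvement on the exponent $n^2$ of exhaustive search. We give two applications: 1) Equivalence of polynomial maps of any fixed degree is decidable in time $q^{O(n)}$. 2) Affine equivalence of Boolean functions of any fixed degree is decidable in time polynomial in the length of the truth table.
\end{abstract}
\maketitle

\section{Introduction}
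Multilinear maps are usually studied through invariants, such as the subrank, the partition rank, the geometric rank, and the isotropy and completeness indices of Chen and Ye \cite{CY}. Behind all of them stands the problem of deciding whether two multilinear maps differ only by a change of bases. For spaces of dimension at most $n$ over $\F_q$, exhaustive search solves it in time $q^{O(n^2)}$. The natural goal is $q^{O(n)}$. For tensors of order three, this is the bound needed to test isomorphism of $p$-groups of class two in polynomial time, a problem that has motivated the algorithmic study of isotropic subspaces \cite{BCGQS}. The goal was first reached on average \cite{LQ,GQT}. Sun \cite{Sun} obtained the first worst-case improvement in order three. It was sharpened to $q^{\widetilde O(n^{3/2})}$ in \cite{IMQSZ}, and characteristic two was treated in \cite{GIQS}. Very recently Qiao and Zhang \cite{QZ} reached $q^{O(n)}$ in order three. We quote their result from \cite{ZWZ}, which extends it to rings.

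For order $d\ge4$ we know of no worst-case bound of the form $q^{o(n^2)}$. There is a polynomial-time reduction to order three \cite{GQ}, but it increases the dimension polynomially. Such a loss is unavoidable. There are at least $q^{n^d-dn^2}$ isomorphism classes of order $d$, so an encoding that keeps them distinct needs order-three tensors of dimension $\Omega(n^{d/3})$. In this paper we obtain the bound $q^{O(n)}$ in every order and over every finite field. The results are stated in Subsections~\ref{subsec:main} and~\ref{subsec:app}.

\subsection{Main theorems}\label{subsec:main}
If a group $\Gamma$ acts on a set containing $t$ and $t'$, we write $\Trans_\Gamma(t,t')\coloneqq\{g\in\Gamma: gt=t'\}$. This \emph{transporter} is empty or is a coset of the stabilizer $\Gamma_t$. To compute it means to report that it is empty, or to give one of its elements and generators of $\Gamma_t$.

\begin{theorem}[Transporters of tensors]\label{thm:main}
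Fix $d\ge1$ and let $\mathbb V=\F_q^n$. Suppose we are given generators of a group $\Gamma\le\GL(\mathbb V)$, a subquotient $\mathbb M$ of the $\Gamma$-module $(\mathbb V\oplus\mathbb V^*\oplus\F_q)^{\otimes d}$, and $t,t'\in\mathbb M$. Then $\Trans_\Gamma(t,t')$ can be computed in deterministic time $q^{O_d(n)}$.
\end{theorem}

There is no restriction on $\Gamma$ or on the characteristic. The choice of a product of general linear groups gives the result announced in the title.

\begin{theorem}[Isomorphism of multilinear maps]\label{thm:iso}
Fix $d\ge1$. Let $F,F':\mathbb V_1\times\cdots\times\mathbb V_d\to\mathbb W$ be multilinear maps between $\F_q$-spaces of dimension at most $n$. In deterministic time $q^{O_d(n)}$ one can compute the set of all $(g_1,\dots,g_d,g)\in\GL(\mathbb V_1)\times\cdots\times\GL(\mathbb V_d)\times\GL(\mathbb W)$ with
\[
F'(g_1v_1,\dots,g_dv_d)=gF(v_1,\dots,v_d)\quad\text{for all }v_1,\dots,v_d.
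\]
The same holds if some of the spaces are equal and the corresponding maps are required to coincide. This covers alternating maps, symmetric maps and $d$-ary algebras.
\end{theorem}

Our starting point is the Ramsey-type theorem of \cite{CY}: a multilinear map on large spaces has a large complete subspace or a large totally isotropic subspace. A complete subspace helps an isomorphism test, because the images of a few vectors then determine the images of many. A totally isotropic subspace seems to give nothing. Lemma~\ref{lem:span} turns this second alternative to use. If a guess determines few new vectors, then the map vanishes on a subspace of small codimension, and the next guess can be made in the small quotient. Thus each guess is paid for by the progress of the previous one.

The main difficulty is that the recursion does not stay among tensors. It produces affine spaces, possibly without fixed points, over subquotients of tensor powers. In small characteristic these have no useful slices. We replace a point of such a space by a vector-valued polynomial map, to which Lemma~\ref{lem:span} can be applied one degree at a time.

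The recursion on groups follows Luks \cite{Luks82,Luks92,Luks99}. The combination of guessed vectors with spaces of low-rank matrices comes from \cite{Sun,IMQSZ}. We do not use the results of \cite{QZ,ZWZ}, and we claim no new bound in order three. The proof depends on the classification of finite simple groups through Theorem~\ref{thm:LL}.

\subsection{Applications}\label{subsec:app}
\subsubsection{Polynomial equivalence}
The following bound was known on average for forms \cite{GQT}.

\begin{corollary}[Equivalence of polynomial maps]\label{cor:poly}
Fix $d$. Let $P,P':\F_q^n\to\F_q^m$ be given by polynomials of degree at most $d$. The pairs $(g,g')$ of invertible affine maps with $P'\circ g=g'\circ P$ can be computed in deterministic time $q^{O_d(n+m)}$. Equality may be understood formally or as equality of functions, and either map may be required to be linear. In particular, projective equivalence of hypersurfaces of degree $d$ in $\mathbb P^n$ over $\F_q$ is decidable in time $q^{O_d(n)}$.
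\end{corollary}

\subsubsection{Boolean functions}
For a truth table of length $N=2^n$, exhaustive search over the affine group takes time $N^{O(\log N)}$.

\begin{corollary}[Affine equivalence of Boolean functions]\label{cor:bool}
For each fixed $d$, affine equivalence of Boolean functions of algebraic degree at most $d$ is decidable in time polynomial in the length of the truth table. The same holds for extended affine equivalence of maps $\F_2^n\to\F_2^n$ of degree at most $d$.
\end{corollary}

\subsection{Organization}
Section~\ref{sec:prelim} collects facts on algorithms, spaces of linear maps, polynomial maps and classical groups. In Section~\ref{sec:tasks} we set up the recursion and deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:key}. Section~\ref{sec:alg} contains three technical results, which are used in Section~\ref{sec:red} to prove that proposition. The remaining statements are derived in Section~\ref{sec:applications}.

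\section{Preliminaries}\label{sec:prelim}
Implied constants depend only on $d$. Spaces, modules, ranks and dimensions are over the prime field $\F_p$ unless another field is named. We fix a space $V$ of dimension $n$ and call an algorithm \emph{efficient} if it runs in deterministic time $p^{O(n)}$. A construction is \emph{canonical} if it commutes with isomorphisms of its input. For an irreducible module $U$ we put
\[
a(U)\coloneqq\dim U,\qquad e(U)\coloneqq\dim\End(U),\qquad m(U)\coloneqq a(U)/e(U).
\]
Thus $m(U)$ is the dimension of each irreducible constituent of $U\otimes\overline\F_p$.

\subsection{Computing with groups and modules}
A subgroup of $\GL(V)$ is a permutation group on $p^n$ points. Hence the following can be computed efficiently \cite{Seress,KaL}: orders, membership, kernels and preimages for actions on subquotients of $V$, derived series, and minimal normal subgroups of quotients. For a subgroup of index $p^{O(n)}$ with a membership test, we can find generators, coset representatives, and its intersection with a given coset. For matrix algebras and modules of dimension $p^{O(n)}$, we can find radicals, Wedderburn decompositions, composition series and isomorphisms \cite{Ronyai,CIK}.

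Let $\Gamma\le\GL(V)$ act affinely on an affine space $A$ with translation module $W$. All such spaces below have dimension $n^{O(1)}$, and the actions are efficiently computable. Let $W_0\subseteq W$ be a submodule. If the transporter between the images of $t,t'$ in $A/W_0$ is $x\Gamma'$, then
\begin{equation}\label{eq:layer}
\Trans_\Gamma(t,t')=x\Trans_{\Gamma'}(t,x^{-1}t').
\end{equation}
The right side is a problem in the affine $\Gamma'$-space $t+W_0$.

\begin{lemma}[Two easy cases]\label{lem:easy}
$\Trans_\Gamma(t,t')$ can be computed efficiently if
\begin{enumerate}[label=(\alph*)]
\item every composition factor of $W$ has $p^{O(n)}$ elements, or
\item a given normal subgroup $\Gamma_0$ acts on $A$ transitively by translations.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use \eqref{eq:layer} and enumerate an orbit in each layer. For (b), compute the kernel of $\Gamma_0\to W$ one coordinate at a time. Linear algebra gives an element of $\Gamma_0$ with any prescribed translation vector. Multiply each generator of $\Gamma$ by such an element so that it fixes $t$. These products and the kernel generate $\Gamma_t$.
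\end{proof}

\subsection{Spaces of linear maps}
Let $\mathcal M\subseteq\Hom(X,U)$ be a subspace and let $\alpha,\beta$ be positive integers. The function $X^0\mapsto\alpha\dim\mathcal MX^0-\beta\dim X^0$ on subspaces of $X$ is submodular, so it has a least minimizer. For $\alpha=\beta=1$, a minimizer is found in deterministic polynomial time in \cite{IQS}. Applying this to $\mathcal M\otimes\Hom(\F_p^\beta,\F_p^\alpha)$ handles all $\alpha,\beta$. Replacing $(\alpha,\beta)$ by $(N\alpha,N\beta-1)$ with $N>\dim X+1$ singles out the least minimizer.

We use the metric $\dist(X,X')\coloneqq\dim(X+X')-\dim(X\cap X')$ on subspaces. Part (b) below is a computable form of the principle that a family of nearby subspaces has an invariant neighbor; compare \cite{Wagner,KP}.

\begin{lemma}[Compression and median]\label{lem:compress}
The following can be constructed canonically in polynomial time.
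\begin{enumerate}[label=(\alph*)]
\item Given $\mathcal M\subseteq\Hom(X,U)$ whose members have rank at most $\rho$, a subspace $X^0\subseteq X$ with $\dim X/X^0+\dim\mathcal MX^0\le4\rho$.
\item Given a nonempty set $\mathcal R$ of subspaces of $X$ with pairwise distances at most $\rho$, a subspace within distance $\rho$ of some member of $\mathcal R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The minimum of the left side is the noncommutative rank of $\mathcal M$. It is at most $2r$, where $r$ is the rank of a generic member over $\overline\F_p$ \cite{FR}. A nonzero $r\times r$ minor has degree $r$ and vanishes to order at least $r-\rho$ at every $\F_p$-point of $\mathcal M$. The Schwartz--Zippel lemma with multiplicities \cite{DKSS} gives $r-\rho\le r/p$, so $r\le2\rho$. Take the least minimizer.

(b) Let $\mathcal M$ be spanned by the quotient maps $X\to X/R$, viewed as maps into $\bigoplus_{R\in\mathcal R}X/R$. Up to a constant, $\sum_R\dist(X^0,R)$ equals $2\dim\mathcal MX^0-|\mathcal R|\dim X^0$. Its least minimizer has average distance at most $\rho$ from the members of $\mathcal R$.
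\end{proof}

\subsection{Polynomial maps}
If a map $P:Y\to U$ has degree at most $k$, its $k$-fold finite difference $\partial^kP:Y^k\to U$ is symmetric and multilinear. It vanishes whenever $p$ of its arguments coincide. Conversely, every $T$ with these properties is of the form $\partial^kP$; compare \cite{TZ}. Indeed, take $P(y)=\sum_\alpha T(\alpha)y^\alpha/\alpha!$, where $\alpha$ runs over the $k$-element multisets of basis vectors with all multiplicities less than $p$.

\subsection{Classical groups}
We fix a constant $m_0$, sufficiently large in terms of $d$. A \emph{classical group} is $L=\SL(U)$, $\Sp(U)$, $\SU(U)$ or $\Omega(U)$. Here $U$ has dimension $m\ge m_0$ over a field $\E$ of order $p^e$, and the associated form $B$ is nondegenerate. Put $a=em$. We refer to \cite{Taylor,KL} for standard facts.

A \emph{hyperbolic pair} consists of singular vectors $x,x'$ with $B(x,x')=1$, and we call them \emph{partners}. For $\SL(U)$ we let $B$ be the natural pairing and take $(x,x')\in U\times U^*$. A \emph{frame} $h$ is a sequence of mutually orthogonal hyperbolic pairs. All frames have length $O(1)$. We write $H$ for the $\E$-span of the members of $h$ that lie in $U$, and $U_h\subseteq U$ for the space orthogonal to $h$. Then $U=H\oplus U_h$, and the pointwise stabilizer $L_h$ is the group of the same type on $U_h$.

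The unipotent radical $N_x\le L$ of the stabilizer of $\E x$ acts regularly on the partners of $x$. Its elements $n(u,c)$ are given by
\[
n(u,c)x'=x'+u+(c+\kappa(u))x,\qquad u\perp x,x',\quad c\in\E^0.
\]
The pair $(\E^0,\kappa)$ is $(0,0)$ for $\SL$, $(\E,0)$ for $\Sp$, and $(0,-Q)$ for $\Omega$, where $Q$ is the quadratic form. For $\SU$, the space $\E^0$ consists of the elements of trace zero and $\kappa(u)=-\theta B(u,u)$, where $\theta+\bar\theta=1$. In all cases
\begin{equation}\label{eq:law}
n(u,c)n(u',c')=n(u+u',c+c'+b(u,u'))
\end{equation}
with $b$ bilinear over $\F_p$. Moreover $(n(u,c)-1)U\subseteq\E x+\E u$, and $N_x$ acts trivially on the factors of a flag of length three in $U$. The group $N_{x'}$ is described in the same way.

\begin{lemma}[Moving frames]\label{lem:frames}
Let $h$ be a frame.
\begin{enumerate}[label=(\alph*)]
\item There are an $L_h$-module $Y$ and a map $\gamma:Y\to L$ with the following properties. The module $Y$ is the direct sum of $O(1)$ copies of $U_h$, of $O(1)$ copies of $U_h^*$ if $L=\SL(U)$, and of a trivial module of dimension $O(e)$. The element $\gamma(y)$ is a product of $O(1)$ factors $n(u,c)$ whose parameters are linear in $y$. We have
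\[
\gamma(sy)=s\gamma(y)s^{-1}\quad(s\in L_h),\qquad(\gamma(y)-1)U\subseteq H+\langle y\rangle,
\]
where $\langle y\rangle$ is the $\E$-span of the components of $y$ in the copies of $U_h$. Every frame $h'$ of the same length as $h$ satisfies $\gamma(y)h'=h$ for some $y$.
\item If $h'$ is another frame and $u\in U\setminus(H+H')$, then the orbit of $u$ under $L_h\cap L_{h'}$ has at least $p^{a-O(e)}$ elements. The frames may be empty.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $(x,x')$ be the first pair of $h$, and let $(z,z')$ be any hyperbolic pair. Using $N_{x'}$ we arrange that $z\notin\E x$. Then $x$ and $z$ have a common partner. The element of $N_x$ sending it to $x'$ makes $z$ a partner of $x'$. Next, an element of $N_{x'}$ sends $z$ to $x$, and an element of $N_x$ sends $z'$ to $x'$. Repeat this in the orthogonal complement of $(x,x')$. Let $y$ list the parameters of all factors used, and let $\gamma(y)$ be their product.

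(b) Choose a singular $x$ orthogonal to both frames but not to $u$; for $\SL$, take $x\in U^*$. If $w$ is orthogonal to both frames, then $n(w,0)\in N_x$ fixes them. Modulo $\E x$ it sends $u$ to $u+\lambda w$, with $\lambda\ne0$ independent of $w$. The possible $w$ form a subspace of $\E$-codimension $O(1)$.
\end{proof}

\begin{theorem}[Bases of quasisimple linear groups \cite{LL}]\label{thm:LL}
Let $G\le\GL_m(\E)$ have a normal quasisimple subgroup $L$ that is absolutely irreducible. Then one of the following holds: $G$ has a base of at most six vectors; $L$ is alternating and acts on its fully deleted permutation module; or $L$ is a special linear, symplectic, special unitary or orthogonal group acting on its natural module, defined over a subfield of $\E$.
\end{theorem}

\section{Tasks and reductions}\label{sec:tasks}
\begin{definition}[Task and weight]
A \emph{task} consists of $\Gamma\le\GL(V)$, points $t,t'$ of an affine $\Gamma$-space $A$ with translation module $W$, and a list $U_1,\dots,U_k$ of subquotients of $V$ with $0\le k\le d$. We require that every composition factor of $W$ be a composition factor of $U_1\otimes\cdots\otimes U_k$. To solve the task is to compute $\Trans_\Gamma(t,t')$.

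The task is \emph{simple} if $W$ is irreducible and all $U_i$ are irreducible and nontrivial. Its \emph{weight} is then
\[
\psi(U_1,\dots,U_k)\coloneqq\sum_{i=1}^k\bigl(a(U_i)+m(U_i)\bigr)+\sum_{[M]}\dim M,
\]
where $[M]$ runs over the distinct isomorphism classes among $U_1,U_1^*,\dots,U_k,U_k^*$.
\end{definition}

A \emph{refinement} of the list for a subgroup $\Gamma'$ is obtained by replacing each $U_i$ by one of its $\Gamma'$-composition factors and deleting trivial modules. Under refinement, no $a(U_i)$ or $m(U_i)$ increases. Nor does the last sum, since nonisomorphic composition factors of $M$ have total dimension at most $\dim M$.

\begin{definition}[Reduction]
A \emph{reduction} of a simple task consists of a subgroup $\Gamma'\le\Gamma$ and a list of $b$ left cosets of $\Gamma'$ whose union contains $\Trans_\Gamma(t,t')$. It may also discard some $U_i$, provided that the others still define a task for $\Gamma'$. Its \emph{gain} $x$ is the least decrease of $\psi$ over all refinements of the retained list for $\Gamma'$. It is \emph{admissible} if $b\le p^{Cx}$, and either $x>0$ or $\Gamma'\ne\Gamma$. Here $C$ is a sufficiently large constant depending only on $d$.
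\end{definition}

\begin{proposition}[Existence of reductions]\label{prop:key}
There is an efficient algorithm that, given a simple task, solves it or finds an admissible reduction.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:key}]
To solve a task, apply \eqref{eq:layer} repeatedly, each time with a maximal submodule for the current group. Each layer is irreducible, so it is a composition factor of the tensor product of some refinement, which we find by trial. This gives a sequence of simple tasks whose dimensions add up to at most $\dim W$.

To solve a simple task, apply Proposition~\ref{prop:key}. If it returns a reduction, solve the task $(\Gamma',A,t,g^{-1}t')$ for every listed coset $g\Gamma'$. Then merge the resulting cosets into $\Trans_\Gamma(t,t')$.

Consider the recursion tree below a simple task of weight $\psi$. Its children fall into $b\le p^{Cx}$ groups. In each group the dimensions add up to at most $\dim W$ and the weights are at most $\psi-x$. By induction the tree has at most $p^{C\psi}\dim W$ leaves. At each level the group or the weight decreases, so the depth is at most $\psi+\log_2|\GL(V)|$. As $\psi\le4dn$, every task is solved efficiently.

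Finally, regard $V=\mathbb V\oplus\mathbb V^*\oplus\F_q$ as a space over $\F_p$. Its tensor power over $\F_q$ is a quotient of its tensor power over $\F_p$. Hence $A=\mathbb M$ and $U_1=\dots=U_d=V$ define a task, and $|V|=q^{2n+1}$.
\end{proof}

\section{Algebraic technicalities}\label{sec:alg}
The goal of this section is to prove Proposition~\ref{prop:poly} and Lemma~\ref{lem:isom}. A \emph{slice} of a multilinear map is a linear map obtained by fixing all arguments but one.

\begin{lemma}[Thin slices and large span]\label{lem:span}
Let $k=O(1)$ and $0<\delta<1$, and let $Y$ and $U$ have dimension $O(a)$. Suppose that all slices of a multilinear map $T:Y^k\to U$ have rank at most $\delta a$, but that its values span a space of dimension greater than $\delta a$. Then one can canonically construct, in time $p^{O(a)}$, a nonempty set of $p^{O(a)}$ subspaces of $U$ with dimensions in $(\delta a,6\delta a]$.
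\end{lemma}
\begin{proof}
We use induction on $k$. The hypotheses force $k\ge2$. Put $X=Y^{\otimes(k-1)}$. If $T(\cdot,z):X\to U$ has rank greater than $\delta a$ for some $z\in Y$, return the union of the sets given by induction for all such $z$.

Otherwise Lemma~\ref{lem:compress}(a) gives $X^0\subseteq X$ and $Z_1\subseteq U$ with $T(X^0,Y)\subseteq Z_1$ and $\dim X/X^0+\dim Z_1\le4\delta a$. Let
\[
T_1:X_1\times Y_1\to U/Z_1,\qquad X_1=X/X^0,\quad Y_1=Y,
\]
be the induced map. The rank of $T_1(x,\cdot)$ is at most $\delta a$ if $x$ is the image of a pure tensor. If it exceeds $\delta a$ for some $x$, then taking partial sums gives an $x$ for which it lies in $(\delta a,2\delta a]$. In that case return the preimages in $U$ of $T_1(x,Y_1)$ for all such $x$.

We may now assume that all slices of $T_1$, in both directions, have rank at most $\delta a$. We run a branching process whose states are bilinear maps $T_i:X_i\times Y_i\to U/Z_i$. If $\dim Z_i>\delta a$, output $Z_i$ and stop. Otherwise $T_i\ne0$, by the hypothesis on the span. Let $\rho_i\ge1$ be the largest rank of a map $T_i(x,\cdot)$. Lemma~\ref{lem:compress}(a) gives $Y_i^0\subseteq Y_i$ such that
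\[
\dim Y_i/Y_i^0+\dim T_i(X_i,Y_i^0)\le4\rho_i,
\]
where sets of values are replaced by their spans. Branch over all $x\in X_i$ attaining $\rho_i$. Let $Z_{i+1}$ be the preimage of $T_i(x,Y_i)+T_i(X_i,Y_i^0)$, and put $X_{i+1}=Y_i/Y_i^0$ and $Y_{i+1}=X_i$. Let $T_{i+1}$ be the induced map, with its arguments exchanged.

Slice ranks do not increase, so $\rho_i\le\delta a$. Moreover,
\[
\rho_i\le\dim Z_{i+1}-\dim Z_i\le5\rho_i,\qquad\dim X_{i+1}\le4\rho_i.
\]
Thus every branch ends with a subspace of dimension in $(\delta a,6\delta a]$. Along a branch we have $\sum\rho_i\le6\delta a$, and hence $\prod|X_i|\le p^{28\delta a}$. This bounds the number of branches.
\end{proof}

Now let $D=O(1)$ be a positive integer, and put $\delta\coloneqq1/(100D)$. Suppose that $a\ge100$, $\dim Y=O(a)$ and $a/2\le\dim U_0\le a$. Let $I\subseteq\Hom(Y,U_0)$ be a subspace of dimension at most $\delta a/(4D)$ whose nonzero members are surjective. A \emph{witness} is either
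\begin{enumerate}[label=(\roman*)]
\item a subspace of $U_0$ with dimension in $(\delta a,a/10]$, or
\item a linear map $M:Y\to U_0/Z'$ with $\dim Z'\le a/10$, such that $M-\varphi$ has rank greater than $\delta a/2$ for every $\varphi\in I$.
\end{enumerate}

\begin{proposition}[Dichotomy for polynomial maps]\label{prop:poly}
To each map $P:Y\to U_0$ of degree at most $D$ one can attach, canonically in $(P,I)$ and in time $p^{O(a)}$, a set $\Wit(P)$ of $p^{O(a)}$ witnesses with the following property. If $\Wit(P)=\emptyset$, then there is a subspace $Z$ of dimension at most $a/50$ such that $P(y)\in Z+Iy$ for all $y\in Y$.
\end{proposition}
\begin{proof}
For $k=D,\dots,1$ we maintain a canonical subspace $Z$ of dimension at most $(D-k)\delta a$. We also maintain a map $c:Y\to I$ of degree less than $D$, not necessarily canonical, such that $P(y)-c(y)y$ has degree at most $k$ modulo $Z$. Initially $Z=0$ and $c=0$. Let $T:Y^k\to U_0/Z$ be the $k$-fold difference of $P(y)-c(y)y$.

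We first determine how $T$ depends on $c$. For a symmetric multilinear $\chi:Y^{j-1}\to I$ with $j\le D$, put
\[
[\chi](y_1,\dots,y_j)\coloneqq\sum_{i=1}^j\chi(y_1,\dots,\widehat{y_i},\dots,y_j)\,y_i.
\]
If $c'$ has degree at most $j-1$, then $\partial^j(c'(y)y)=[\partial^{j-1}c']$. If $[\chi]\equiv0$ modulo $Z$, then $\chi(y_2,\dots,y_j)$ has image in the proper subspace $Z+\sum_{i\ge2}Iy_i$, so $\chi=0$. Therefore two valid choices of $c$ differ by a map of degree less than $k$, and the resulting maps $T$ differ by some $[\chi]$. In particular, the slice
\[
T(\cdot,y_2,\dots,y_k):Y\longrightarrow U_0\Big/\Bigl(Z+\sum_{i\ge2}Iy_i\Bigr)
\]
is canonical modulo $I$. If some of these classes modulo $I$ contain no map of rank at most $\delta a/2$, return all members of all such classes. They are witnesses of type (ii).

Otherwise, for each $y_2,\dots,y_k$ there is $\varphi(y_2,\dots,y_k)\in I$ such that $T(\cdot,y_2,\dots,y_k)-\varphi(y_2,\dots,y_k)$ has rank at most $3\delta a/4$ as a map into $U_0/Z$. A nonzero member of $I$ has rank greater than $3\delta a$ modulo $Z$. Hence $\varphi$ is unique, symmetric and multilinear, and it vanishes when $p$ arguments coincide. So $\varphi=\partial^{k-1}c_1$ for some $c_1:Y\to I$ of degree less than $k$.

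Adding $[\chi]$ to $T$ adds $\chi$ to $\varphi$, so $T-[\varphi]$ is canonical. Its slices have rank at most $\delta a$. If its span has dimension greater than $\delta a$, return the preimages in $U_0$ of the subspaces given by Lemma~\ref{lem:span}. They are witnesses of type (i). If not, add the span to $Z$, replace $c$ by $c+c_1$, and go on to $k-1$.

If no witness is ever returned, then in the end $P(y)-c(y)y$ is constant modulo $Z$. Adjoining $P(0)$ to $Z$ completes the proof.
\end{proof}

For odd $p$, the next problem is solved by the $*$-algebra method of \cite{BW,IQ}. Our time bound allows a short version of that method which includes $p=2$.

\begin{lemma}[Isometries]\label{lem:isom}
Given two systems of $N^{O(1)}$ endomorphisms and bilinear forms on a space of dimension $N$, the set of isomorphisms between them can be computed in time $p^{O(N)}$.
\end{lemma}
\begin{proof}
Add the dual space, the two projections, and the symmetric evaluation form. Each bilinear form then becomes an endomorphism. So we may suppose that each system consists of one nondegenerate symmetric form and a list of endomorphisms closed under adjoints. By a module isomorphism test, we may also suppose that the two lists coincide.

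Let $\mathcal A$ be the centralizer of the list, $J$ its radical, and $*$ the adjoint for the first form. The second form is given by a unit $s=s^*$ of $\mathcal A$. We must find all $u\in\mathcal A^\times$ with $u^*su=1$.

Modulo $J$ the equation splits over the orbits of $*$ on the simple factors of $\mathcal A/J$. On two exchanged factors, one component of $u$ is arbitrary and determines the other. On a stable factor, the equation asks for the isometries between two nondegenerate symmetric, alternating or Hermitian forms. These are obtained from the normal forms.

Suppose that the equation is solved modulo $J^i$. We may assume $s\equiv1$ modulo $J^i$. The group of solutions acts on the affine space $1+\mathcal H$, where $\mathcal H$ is the self-adjoint part of $J^i/J^{i+1}$. Its normal subgroup $1+J^i$ acts by the translations in $\mathcal T=\{x+x^*:x\in J^i/J^{i+1}\}$. For odd $p$ we have $\mathcal H=\mathcal T$. For $p=2$, the action $x\mapsto u^*xu$ on $\mathcal H/\mathcal T$ is additive in $u$. It therefore makes $\mathcal H/\mathcal T$ an $\mathcal A$-module, whose composition factors have dimension $O(N)$. Now \eqref{eq:layer} and the two parts of Lemma~\ref{lem:easy} give the solutions modulo $J^{i+1}$.
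\end{proof}

\section{Constructing admissible reductions}\label{sec:red}
This section proves Proposition~\ref{prop:key}. Fix a simple task. We may assume that $\Gamma$ does not fix $t$. Since $W$ is irreducible, the orbit of $t$ then spans $A$ affinely.

The kernel of $\Gamma$ on $\bigoplus U_i$ acts on $A$ by translations, and these form a submodule of $W$. If this submodule is $W$, Lemma~\ref{lem:easy}(b) solves the task. We therefore assume that the kernel acts trivially on $A$.

\subsection{Passing to classical groups}
\begin{lemma}[Non-classical actions]\label{lem:nonclassical}
Let $G$ be the image of $\Gamma$ on $U=U_i$, and put $\E=\End_G(U)$ and $a=a(U)$. One can efficiently find an admissible reduction, unless $G$ has a normal classical subgroup $L$, with natural module $U$ over $\E$, such that $G/L$ is solvable of order $p^{O(a)}$.
\end{lemma}
\begin{proof}
Write $e=e(U)$ and $m=m(U)$. We shall exhibit a subgroup of $G$ and use all cosets of its preimage in $\Gamma$. If $|G|\le p^{O(a)}$, the trivial subgroup has gain at least $a$. This covers the cases where $m<m_0$ or $G$ is abelian.

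Suppose that $G$ has a nonscalar normal subgroup $N$ that is not absolutely irreducible over $\E$. By Clifford's theorem, the algebra $\E[N]$ spanned by $N$ is semisimple. There are three cases.
\begin{itemize}
\item[$\diamond$] Its center is not a field. Then $G$ permutes the $r\ge2$ homogeneous components of $U$ transitively. The stabilizer of a set of $\lfloor r/2\rfloor$ components has index at most $2^r\le p^a$ and gain at least $a/3$.
\item[$\diamond$] Its center is a proper extension of $\E$. The centralizer of that field has index at most $m$ and gain at least $m/2$.
\item[$\diamond$] Its center is $\E$. Then $\E[N]$ and its centralizer are matrix algebras over $\E$ of degrees $m_1,m_2\ge2$, with $m_1m_2=m$. The kernel of the action of $G$ on the smaller one has index at most $p^a$ and gain at least $a/2$.
\end{itemize}

Now let $N/Z(G)$ be a minimal normal subgroup of $G/Z(G)$. We may assume that $N$ is absolutely irreducible.

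If $N/Z(G)$ is abelian, representatives of its elements are eigenvectors for conjugation by $N$, with distinct characters. They are thus linearly independent, and $|N/Z(G)|\le m^2$. An element of $G$ is determined up to scalars by its action on at most $2\log_2m$ elements of $N$. Hence $|G|\le(p^em^2)^{1+2\log_2m}\le p^{O(a)}$.

If $N$ has $r\ge2$ quasisimple components, then $2^r\le m$. The normalizer of one component has index $r$ and contains $N$. Apply the three cases above to this normalizer and this component. The gain is at least $m/3$, which pays for the extra factor $r$.

It remains to apply Theorem~\ref{thm:LL} to the quasisimple group $L=[N,N]$. In its first case $|G|\le p^{6a}$. In the second case, $L$ is alternating of degree $r\le m+2$. Take a vector with $\lfloor r/6\rfloor$ entries $1$, as many entries $-1$, and all other entries $0$. Its stabilizer preserves the set of zero entries, and so has gain at least $a/4$. We find such a vector by trying all vectors. In the third case, $G/L$ is solvable of order $p^{O(a)}$. If the natural module is defined over a proper subfield of $\E$, then $L$ itself has gain at least $a/2$. Otherwise we are in the stated exception.
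\end{proof}

We now assume that all $U_i$ fall under the exception. Let $S$ be the last term of the derived series of the image of $\Gamma$ on $\bigoplus U_i$. It is a perfect subdirect product of classical groups. Hence $S=L_1\times\cdots\times L_r$, where the $L_j$ are quasisimple and each $U_i$ is acted on nontrivially by exactly one $L_j$.

An isomorphism between simple classical groups of large dimension is induced by a semilinear map, possibly composed with duality \cite[Theorem~2.1.4 and Proposition~2.9.1]{KL}. Two homomorphisms from a perfect group that agree modulo the center are equal. Thus the modules $U_i$ belonging to $L_j$ are isomorphic or dual as $L_j$-modules, and $L_j$ is a classical group acting on them naturally.

Let $U$ be a module of largest dimension in the list, say one belonging to $L_1$. From now on,
\[
a=a(U),\qquad e=e(U),\qquad m=m(U),\qquad\E=\End_\Gamma(U).
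\]
The preimage $\Gamma_1$ of $S$ is normal in $\Gamma$ and has index $p^{O(a)}$. Since $m\ge m_0$, every quantity $O(e)$ is an arbitrarily small fraction of $a$.

As an $S$-module, $W$ is a direct sum of irreducible modules of equal dimension. If that dimension is at most $a$, we solve the task by applying Lemma~\ref{lem:easy}(a) to each coset of $\Gamma_1$. If $L_1$ acts trivially on $W$, we pass to $\Gamma_1$ and discard the modules belonging to $L_1$, with gain at least $a$. We exclude these two cases. As $L_1$ is normalized by $\Gamma$, it has no nonzero fixed vector in $W$.

\begin{lemma}[Transporters of subspaces]\label{lem:subspace}
Let $\mathbb B$ be a direct sum of $O(1)$ modules from the list $U_1,U_1^*,\dots,U_k,U_k^*$ and of a trivial module of dimension $O(a)$. Transporters in $\Gamma$ between subspaces of $\mathbb B$ can be computed efficiently.
\end{lemma}
\begin{proof}
We may assume that every $U_i$ occurs in $\mathbb B$. Let $\widehat S\le\GL(\mathbb B)$ consist of the maps that commute with $\End_S(\mathbb B)$ and preserve all $S$-invariant bilinear forms. On the natural modules it is a product of general linear groups and full isometry groups. It contains $S$ with index $p^{O(a)}$; in characteristic two, note that $[\Sp(U_i):\Omega(U_i)]\le2|U_i|$.

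Encode a subspace $R$ by the space $\mathbb B\oplus R$, its two projections, and the inclusion $R\to\mathbb B$. Lemma~\ref{lem:isom} then gives transporters in $\widehat S$. Intersect with $S$, take preimages in $\Gamma_1$, and repeat for each coset of $\Gamma_1$.
\end{proof}

\subsection{From points to polynomial maps}
From now on, a frame $h$ means one frame for each $L_j$, and $S_h$ is its pointwise stabilizer in $S$. The symbols $H$ and $U_h$ refer to the frame for $L_1$.

\begin{lemma}[Vector-valued coordinate]\label{lem:pi}
There are a frame $h$ and a nonconstant $S_h$-equivariant affine map from $A$ to $U_h$ or to $U_h^*$.
\end{lemma}
\begin{proof}
Choose an irreducible $S$-submodule $X=X_1\otimes\cdots\otimes X_r$ of $W^*\otimes\overline\F_p$. The factor $X_1$ is nontrivial. If $L_j$ has dimension $m_j$ over its field, then $\dim X_j\le m_j^d$. By Steinberg's restriction theorem \cite{Steinberg}, $X_j$ is the restriction of an irreducible module for the simply connected algebraic group. Call its highest weight $\mu_j$.

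The Weyl orbit of $\mu_j$ has at most $m_j^d$ elements. Since $m_j\ge m_0$, the weight $\mu_j$ involves only the first $d$ fundamental weights, and in type $A$ also the last $d$. Indeed, any other fundamental weight has an orbit of size at least $\binom{\lfloor m_j/2\rfloor}{d+1}$. Order a standard basis $x_1,x_2,\dots$ of each natural module by its weights $\varepsilon_1,\varepsilon_2,\dots$. In these coordinates, $\mu_j$ is supported on the first $d$ and last $d$ positions. Let $h$ be the frame formed by the first $2d$ and last $2d$ basis vectors in each factor, together with the dual functionals for $\SL$.

By Steinberg's tensor product theorem, $X_1=\bigotimes_iL(\nu_i)^{(p^i)}$ with $p$-restricted weights $\nu_i$. Fix $i$ with $\nu_i\ne0$. In type $A$ we may suppose, after exchanging $U$ and $U^*$, that $\nu_i$ involves one of the first $d$ fundamental weights. Let $l\le d$ be the last such index. The root operator for $-\alpha_l$ does not annihilate the highest weight vector of $L(\nu_i)$, because $\nu_i$ is restricted.

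Consider the subgroup belonging to the nodes after $l$, stopping before the last $d$ nodes in type $A$. For this subgroup, the vector just obtained is a highest weight vector with the weight of the natural module. The corresponding Weyl module is irreducible, since type $B$ occurs only for odd $p$ \cite{Jantzen}. So the vector generates a natural module. Tensor it with the highest weight vectors of all other factors. We obtain an $S_h$-equivariant embedding
\[
\iota:(U_h\otimes_\E\overline\F_p)^{(p^i)}\longrightarrow X.
\]
Here $\iota(x_s)$ has weight $\mu^0+p^i\varepsilon_s$, where $\mu^0=\mu_1+\dots+\mu_r-p^i\varepsilon_l$.

If $\mu^0=0$, then $X$ is a twist of the natural module, so $W$ has an $S$-composition factor of dimension $a$. This was excluded. Choose a signed permutation $g\in S$ of the basis vectors that, in each factor and at each end, exchanges the outer $d$ positions with the next $d$ and fixes the rest. It commutes with $S_h$ and moves $\mu^0$. Hence $(g-1)\iota\ne0$.

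Send $u$ to the affine function $z\mapsto\iota(u)(g^{-1}z-z)$ on $A$. This assignment is $S_h$-equivariant, and its linear part is $(g-1)\iota$. Its domain is a direct summand of $U_h\otimes_{\F_p}\overline\F_p$, and spaces of homomorphisms commute with field extension. So there is an $S_h$-homomorphism over $\F_p$ from $U_h$ to the affine functions on $A$, with nonzero linear part. Its transpose is the required map.
\end{proof}

We find such a map by linear algebra. Exchanging $U$ and $U^*$ if necessary, we write it as $\pi:A\to U_h$. Take the direct sum of the modules and the product of the maps given by Lemma~\ref{lem:frames}(a) for the groups $L_j$. This gives $\gamma:Y\to S$ with $\dim Y=O(a)$. For $z\in A$, define
\[
P_z:Y\to U_h,\qquad P_z(y)\coloneqq\pi(\gamma(y)z).
\]
Then $P_{sz}(sy)=sP_z(y)$ for $s\in S_h$.

\begin{lemma}[Degree bound]\label{lem:degree}
The maps $P_z$ have degree at most $D=O(1)$, with $D$ independent of $m_0$.
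\end{lemma}
\begin{proof}
Let $N$ be one of the unipotent groups occurring in $\gamma$, and let $\mathfrak n$ be the augmentation ideal of $\F_p[N]$. The flags of length three show that $\mathfrak n^{2d+1}$ annihilates $\bigotimes U_i$, and hence $W$. Regard $A$ as an affine hyperplane in a module of dimension $\dim W+1$. Then $\mathfrak n^{2d+2}$ annihilates that module.

By \eqref{eq:law}, $n(u,c)$ is an ordered product of powers of fixed elements. The exponents lie in $\{0,\dots,p-1\}$ and are polynomials of degree at most two in $(u,c)$. Expand each power as $x^l=\sum_{j<p}\binom lj(x-1)^j$. Terms with total order at least $2d+2$ vanish, so the matrix of $n(u,c)$ has degree at most $4d+2$. Finally, $\gamma(y)$ has $O(1)$ factors.
\end{proof}

Let $I\subseteq\Hom(Y,U_h)$ consist of the $\E$-linear combinations of the projections onto the copies of $U_h$. Then $\dim I=O(e)$ and $Iy=\langle y\rangle$, so Proposition~\ref{prop:poly} applies to $P_z$.

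Embed $Y\oplus U_h$ in a $\Gamma$-module $\mathbb B$ as in Lemma~\ref{lem:subspace}, by enlarging each summand to the corresponding natural module. Regard witnesses as subspaces of $\mathbb B$, replacing a map $M$ by $\{(y,u):My=u+Z'\}$. Let $\Gamma_h\le\Gamma_1$ be the preimage of $S_h$. It has index $p^{O(a)}$ in $\Gamma$. A \emph{mark} of $t$ is a pair
\[
(\Gamma_hg,\;g^{-1}R),\qquad g\in\Gamma,\quad R\in\Wit(P_{gt}).
\]
Since $\Wit$ is canonical, $t$ has $p^{O(a)}$ marks. An element $x\in\Gamma$ carries the marks of $t$ onto those of $xt$. By Lemma~\ref{lem:subspace}, transporters between marks, and between pairs of marks, can be computed efficiently.

\subsection{Points with a mark}
\begin{proposition}[Reduction from marks]\label{prop:marks}
If $t$ has a mark, one can efficiently find an admissible reduction.
\end{proposition}
\begin{proof}
Put $\eta=\delta/2$. Let $\sigma,\tau$ be marks of $t$, possibly equal, and let $\Delta=\Gamma_\sigma\cap\Gamma_\tau$. The transporters from $(\sigma,\tau)$ to all pairs of marks of $t'$ give a reduction with subgroup $\Delta$ and $p^{O(a)}$ cosets. If its gain is at least $\eta a$, we are done. Assume that this never happens. Then every such $\Delta$ has two properties.
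\begin{enumerate}[label=(R\arabic*)]
\item $U$ has a $\Delta$-composition factor $U_\Delta$ of dimension greater than $(1-\eta)a$.
\item $U_\Delta$ does not occur in any $U_i$ or $U_i^*$ that is not $\Gamma$-isomorphic to $U$.
\end{enumerate}
Indeed, some refinement loses less than $\eta a$ in weight, which gives (R1). If (R2) failed, this refinement would have to select $U_\Delta$ from both modules. The last sum in $\psi$ would then fall by at least $\dim U_\Delta$.

Whenever a subgroup $\Delta$ has a composition factor $U_\Delta$ on $U$ of dimension greater than $a/2$, put $\K_\Delta=\End_\Delta(U_\Delta)$. This field contains $\E$. Let $\Pi$ be the projective cover of $U_\Delta$, and consider the exact functor $M^\flat=\Hom_\Delta(\Pi,M)$. It vanishes exactly on the modules in which $U_\Delta$ does not occur. We may identify $U^\flat$ with $\K_\Delta$. For $\Delta$-submodules $X,X'$ of $U\oplus U$, exactness gives
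\begin{equation}\label{eq:gap}
\dist(X,X')\le2(a-\dim U_\Delta)\ \text{ if }X^\flat=X'^\flat,\qquad
\dist(X,X')\ge\dim U_\Delta\ \text{ otherwise}.
\end{equation}
The functor is used only in the analysis. The rest of the proof has three steps.

\begin{enumerate}[label=\arabic*):,leftmargin=*]
\item \emph{For each mark $\sigma$, the group $\Delta=\Gamma_\sigma$ has $\K_\Delta\ne\E$.}
After conjugating, we may assume that $\Delta\le\Gamma_h$ fixes a witness. By (R1), the witness is not of type (i). So it is a $\Delta$-homomorphism $M:Y\to U_h/Z'$, and $(U_h/Z')^\flat=U^\flat$. By (R2), only the copies of $U_h$ contribute to $Y^\flat$. If $\K_\Delta=\E$, then $M^\flat=\varphi^\flat$ for some $\varphi\in I$. The image of $M-\varphi$ then has no factor $U_\Delta$, so its dimension is less than $\eta a=\delta a/2$. This contradicts the definition of a witness.

\item \emph{The extension fields can be grouped into at most $m$ clusters.}
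Choose one mark $\sigma_0$ and put $\ell=[\K_{\Gamma_{\sigma_0}}:\E]$, so that $2\le\ell\le m$. Fix an irreducible $f\in\E[x]$ of degree $\ell$.

For a mark $\sigma$, let $B_1$ be the smallest $\Gamma_\sigma$-submodule of $U$ in which $U_{\Gamma_\sigma}$ occurs. It has a unique maximal submodule $B_0$, and $B_1/B_0=U_{\Gamma_\sigma}$. For each root $\alpha$ of $f$ in $\K_{\Gamma_\sigma}$, put
\[
R(\sigma,\alpha)\coloneqq\{(u,v)\in B_1\oplus B_1:v+B_0=\alpha(u+B_0)\}.
\]
The family of all these subspaces depends $\Gamma$-equivariantly on $t$.

Compare two members by means of $\Delta=\Gamma_\sigma\cap\Gamma_\tau$. The space $R(\sigma,\alpha)^\flat$ is the graph of a root of $f$ in $\K_\Delta$, and different $\alpha$ give different roots. By \eqref{eq:gap}, the distance between two members is less than $2\eta a$ or greater than $(1-\eta)a$. The first alternative therefore defines an equivalence relation. Each member is equivalent to exactly one of the $\ell$ spaces $R(\sigma_0,\alpha)$. So there are $\ell$ classes.

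\item \emph{A median gives an admissible reduction.}
Apply Lemma~\ref{lem:compress}(b) to each class. Let $X$ be one of the resulting subspaces, and let $\Gamma'$ be its stabilizer. Repeat the construction for $t'$ with the same $f$. If it does not produce $\ell$ classes, then $\Trans_\Gamma(t,t')$ is empty. Otherwise the transporters from $X$ to the subspaces obtained for $t'$ give a reduction with at most $\ell\le m$ cosets. We claim that its gain is at least $m/4$.

If not, $U$ has a $\Gamma'$-composition factor $U'$ with $a(U')>3a/4$ and $m(U')>m/2$. Then $e(U')<2e$, so $\K_{\Gamma'}=\E$. Hence $X^\flat=X_0^\flat$ for $\Gamma'$, where $X_0=U\otimes_\E\Lambda$ for some $\E$-subspace $\Lambda\subseteq\E^2$. By \eqref{eq:gap}, $\dist(X,X_0)<a/2$.

On the other hand, $X$ is within $2\eta a$ of some $R(\sigma,\alpha)$. Since $\alpha\notin\E$, applying \eqref{eq:gap} to $\Gamma_\sigma$ gives $\dist(X_0,R(\sigma,\alpha))>(1-\eta)a$. Thus $1-\eta<1/2+2\eta$, which is false. \qedhere
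\end{enumerate}
\end{proof}

\subsection{Points without marks}
In this case little progress may be available, so we must avoid paying for the choice of a frame. We do so by averaging over frames.

\begin{proposition}[Reduction without marks]\label{prop:nomarks}
If $t$ has no mark, one can efficiently find an admissible reduction.
\end{proposition}
\begin{proof}
For $z\in A$ and a frame $h'$ in the $S$-orbit of $h$, choose $s\in S$ with $sh'=h$, and put
\[
v_z(h')\coloneqq s^{-1}\pi(sz)\in U_{h'}.
\]
This does not depend on $s$. Call a nonzero $u\in U$ \emph{heavy} for $z$ if $u\in v_z(h')+H'$ with probability at least $p^{-a/2}$, where $h'$ is uniformly random. The span $\Hv(z)$ of the heavy vectors is efficiently computable, and $\Hv(sz)=s\Hv(z)$ for $s\in\Gamma_1$.

Let $z\in\Gamma t$. Since $\Wit(P_z)=\emptyset$, there is a subspace $Z\supseteq H$ of dimension at most $a/10$ with $P_z(y)\in Z+\langle y\rangle$ for all $y$.

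\begin{enumerate}[label=\arabic*):,leftmargin=*]
\item \emph{For every $h'$ we have $v_z(h')\in Z+H'$.}
Write $v=v_z(h')$ and choose $y$ with $\gamma(y)h'=h$. Lemma~\ref{lem:frames}(a) gives $v=\gamma(y)^{-1}P_z(y)\in Z+\langle y\rangle$. If $s\in L_1$ fixes $h$ and $h'$, then also $\gamma(sy)h'=h$, and so $v\in Z+s\langle y\rangle$.

Suppose that $v\notin Z+H'$. Then for each such $s$, some $u\in\langle y\rangle\setminus(H+H')$ satisfies $su\in v+Z$. For fixed $u$ and random $s$, Lemma~\ref{lem:frames}(b) bounds the probability of this event by $|Z|p^{-a+O(e)}$. There are $p^{O(e)}$ choices of $u$, so the union bound gives a contradiction.

\item \emph{We have $\Hv(z)\subseteq Z$.}
If $u\notin Z$ and $u\in v_z(h')+H'$, then $H'$ meets $u+Z$, which does not contain $0$. Each of the $p^{O(e)}$ nonzero combinations of the basis of $H'$ is uniformly distributed on an orbit of size at least $p^{a-O(e)}$. The probability is therefore at most $|Z|p^{-a+O(e)}<p^{-a/2}$.

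\item \emph{Some $z\in\Gamma t$ has $\Hv(z)\ne0$.}
If $\Hv(z)=0$, then Step~1 and $U_{h'}\cap H'=0$ give
\[
\Pr_{s\in S}[\pi(sz)\ne0]=\Pr_{h'}[v_z(h')\ne0]\le|Z|p^{-a/2}\le p^{-2a/5}.
\]
Suppose this holds for all $z\in\Gamma t$. Choose $\dim W+1\le a^d+1$ points of this orbit that span $A$ affinely. By the union bound, there is one $s$ for which $\pi\circ s$ vanishes at all of them. This is impossible, since $\pi$ is nonconstant.
\end{enumerate}

The subspace $Z_g(t)\coloneqq g^{-1}\Hv(gt)$ depends only on the coset $\Gamma_1g$, and $xZ_g(t)=Z_{gx^{-1}}(xt)$ for $x\in\Gamma$. Hence $Z^*(t)=\sum_gZ_g(t)$ depends $\Gamma$-equivariantly on $t$. It is nonzero by Step~3.

If $Z^*(t)\ne U$, its stabilizer is a proper subgroup of $\Gamma$, because $U$ is irreducible. The transporter from $Z^*(t)$ to $Z^*(t')$ is then an admissible reduction with at most one coset.

If $Z^*(t)=U$, then by Step~2 some partial sum $X=\sum_{g\in\mathcal G}Z_g(t)$ has dimension between $a/3$ and $2a/3$. An element $x\in\Trans_\Gamma(t,t')$ maps $X$ to $\sum_{g\in\mathcal G}Z_{gx^{-1}}(t')$, which depends only on $x\Gamma_1$. So the stabilizer of $X$ in $\Gamma_1$ gives a reduction with $p^{O(a)}$ cosets and gain at least $a/3$. In both cases, the transporters are computed by Lemma~\ref{lem:subspace}.
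\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Combine Lemma~\ref{lem:nonclassical}, the cases excluded after it, and Propositions~\ref{prop:marks} and~\ref{prop:nomarks}. The constants are chosen in the order $D$, $\delta$, $m_0$, $C$, and each depends only on $d$.
\end{proof}

\section{Applications}\label{sec:applications}
Each application amounts to a choice of group and module in Theorem~\ref{thm:main}.

\subsection{Multilinear maps}
\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $\mathbb V$ be the direct sum of the distinct spaces among $\mathbb V_1,\dots,\mathbb V_d,\mathbb W$, and let $\Gamma$ be the product of their general linear groups. Apply Theorem~\ref{thm:main}, with $d+1$ in place of $d$, to $\mathbb M=\mathbb V_1^*\otimes\cdots\otimes\mathbb V_d^*\otimes\mathbb W$.
\end{proof}

\subsection{Polynomial maps and Boolean functions}
\begin{proof}[Proof of Corollaries~\ref{cor:poly} and~\ref{cor:bool}]
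Embed the two affine groups in $\GL_{n+1}(\F_q)$ and $\GL_{m+1}(\F_q)$, and let $\Gamma$ be their product, or the subgroup that is wanted. Homogenize $P$ and append the constant coordinate $1$. This makes $P$ an element of $\mathrm S^d\bigl((\F_q^{n+1})^*\bigr)\otimes\F_q^{m+1}$, where $\mathrm S^d$ is the symmetric quotient of the tensor power.

For equality of functions, divide by the submodule of polynomial maps that vanish on $\F_q^n$. For extended affine equivalence, divide also by the maps of degree at most one. Theorem~\ref{thm:main} applies in each case. Hypersurfaces correspond to homogeneous $P$ with $m=1$ and linear $g,g'$. Boolean functions correspond to $q=2$, $m=1$ and $g'=1$.
\end{proof}

\begin{remark}
The constant in the exponent grows with $d$, and we have not tried to optimize it. Our argument does not give polynomial time for Boolean functions of unbounded degree.
\end{remark}

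\end{document}
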